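\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\BB}{{\mathbf B}}
\newcommand{\alt}{\widetilde{\alpha}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vol}{{\rm vol}}
\newcommand{\lct}{{\rm lct}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\ms}{\par\medskip}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\sect}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\begin{document}
\title{Minimal exponent and Agmon distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the minimal exponent of an arbitrary hypersurface singularity is at least the integrability exponent of the Agmon distance, that is, the distance to the critical locus for the metric $|df|^2|dx|^2$. This gives a sufficient condition for the triviality of the Hodge ideals of every level in terms of a convergent integral. The bound is invariant under bi-Lipschitz changes of coordinates. It is an equality for a class of singularities which contains all non-rational ones and is closed under Thom-Sebastiani sums and cones. We deduce it from a uniform estimate which bounds any oscillatory integral with real analytic phase by the volume of an Agmon ball.
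\end{abstract}
\maketitle

\centerline{\bf Introduction}
\par\bigskip\noindent
Let $f\ne0$ be a holomorphic function germ on $(X,0)=(\C^n,0)$ with $f(0)=0$ and $df(0)=0$. Its critical locus $\Sigma$ may have any dimension. The {\it minimal exponent} $\alt_f$ is the negative of the largest root of $b_f(s)/(s+1)$, where $b_f(s)$ is the local Bernstein-Sato polynomial. Saito \cite{Sa2} showed that it is the first jump of the microlocal $V$-filtration on $\OO_X$, and that it decides which Hodge ideals of $D=f^{-1}(0)$ are trivial.

When $\alt_f\les1$, it is the log canonical threshold, that is, the supremum of the $c$ such that $|f|^{-2c}$ is locally integrable \cite{Ko}. This description stops at 1 because of the smooth points of $D$. The known exact descriptions beyond 1 use higher direct images of logarithmic forms \cite{ChM} or analytic continuation \cite{DLY}. We replace $|f|$ by a function which does not vanish at the smooth points. Set
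$$\rho_f(x):=\inf_{\ga}\int_{\ga}|df|\,|dx|,\qquad\ka_f:=\sup\bigl\{c>0\mid\rho_f^{-2c}\ \hbox{is integrable near}\ 0\bigr\},\leqno(1)$$
where $\ga$ runs over the rectifiable paths from $x$ to $\Sigma$ in a fixed small ball, and the norms are Euclidean. Up to a constant factor, $\rho_f$ is the {\it Agmon distance} from the theory of the Witten Laplacian \cite{HS}. Our main result is the following.
\msn
{\bf Theorem~1.} {\it For every such $f$ we have $\,\alt_f\ges\ka_f$.}
\ms
Since $\rho_f\ges c\,(|f|+|df|^2)$ by (1.1.2) below, this contains the inequality $\alt_f\ges\lct(f,J_f^2)$ of Cluckers, Koll\'ar and Musta\c t\u a \cite{CKM}, where $J_f$ is the Jacobian ideal. It is stronger already for an ordinary point of multiplicity $d$ with $3\les d<n$. There $\lct(f,J_f^2)\les(n+d-2)/(2d-2)$, whereas $\ka_f=\alt_f=n/d$.

For reduced $D$, the inequality $\alt_f\ges p+1$ is equivalent to the triviality of the $p$-th Hodge ideal \cite[Corollary 1]{Sa2}, and to the $p$-Du Bois property \cite{JKSY,MOPW}. The strict inequality is equivalent to $p$-rationality \cite{FL,MP2}. Hence we get the following.
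\msn
{\bf Corollary~1.} {\it Assume $f$ is reduced, and let $p\in\N$. If $\rho_f^{-2c}$ is integrable near $0$ for every $c<p+1$, then the Hodge ideals of $D$ of level $\les p$ are trivial at $0$, and $D$ is $p$-Du Bois there. If it is integrable for some $c>p+1$, then $D$ is $p$-rational at $0$.}
\ms
Let us say that $f$ is {\it sharp} if $\alt_f=\ka_f$.
\msn
{\bf Corollary~2.} {\it {\rm(i)} If $\alt_f\les1$, or if $n\les3$, then $f$ is sharp.

{\rm(ii)} If $f$ and $g$ are sharp, then so is $f(x)+g(y)$.

{\rm(iii)} A homogeneous polynomial of degree $\ges2$ is sharp if the local equation of its projective hypersurface is sharp at every singular point.}
\ms
This covers, for instance, ordinary multiple points, Brieskorn-Pham polynomials, generic determinants and Pfaffians, and all their Thom-Sebastiani sums.

The log canonical threshold is a bi-Lipschitz invariant \cite{BF}. The definition (1) has the same feature, so Theorem~1 gives information of this kind above the value 1.
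\msn
{\bf Corollary~3.} {\it Let $f,g$ be germs as above with $g=f\circ h$, where $h$ is a bi-Lipschitz homeomorphism of $(\C^n,0)$, not necessarily subanalytic. Then $\alt_g\ges\ka_g=\ka_f$. In particular $\alt_g\ges\alt_f$ if $f$ is sharp.}
\ms
We also get an inequality of Teissier's type for singularities which need not be isolated.
\msn
{\bf Corollary~4.} {\it Let $Z_1,\dots,Z_s$ be analytic germs at $0$ with ${\rm codim}\,Z_k\ges k$. Assume that $|df(x)|\ges c\,\dist(x,Z_k)^{\theta_k}$ near $0$ for each $k$, where $c,\theta_k>0$. Then}
$$\alt_f\ges\frac1{1+\theta_1}+\cdots+\frac1{1+\theta_s}.\leqno(2)$$

For isolated singularities, the inequality conjectured by Teissier, with the \L ojasiewicz exponents of general linear sections, was proved by Dirks and Musta\c t\u a \cite{DM}. In that case it implies (2).

Theorem~1 comes from an estimate in real analysis. Let $\BB\subset\C^m$ be the closed unit ball. Let $\G$ be a finite-dimensional real vector space of functions which are holomorphic near $\BB$ and real on $\BB\cap\R^m$. For $G\in\G$ and $z,w\in\BB$, set
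$$d_G(z,w):=\in f_{\ga}\int_{\ga}|dG|\,|dz|,\qquad r_G(z):=\inf_{w\in\BB}\bigl(d_G(z,w)+|dG(w)|\bigr),\leqno(3)$$
where the first expression is the infimum over the rectifiable paths $\ga$ from $z$ to $w$ in the {\it complex} ball $\BB$.
\msn
{\bf Theorem~2.} {\it Let $\phi$ be a smooth function supported in $\{|x|\les1/2\}\subset\R^m$, and let $\eta,K>0$. There is a constant $C$ such that, for all $\la\ges1$ and all $G\in\G$ with $|dG|\les1$ on $\BB$,}$$\Bigl|\int_{\R^m}e^{i\la G}\phi\,dx\Bigr|\les C\,\vol\bigl\{x\in\BB\cap\R^m\mid r_G(x)\les\la^{\eta-1}\bigr\}+C\la^{-K}.\leqno(4)$$

No convexity or non-degeneracy is assumed, and the resulting decay rate may exceed 1. Earlier bounds for oscillatory integrals by volumes include those of Bruna, Nagel and Wainger for convex phases \cite{BNW}, the o-minimal stationary set method of \cite{BGZZ}, and Greenblatt's estimates along weighted gradient flows \cite{Gr}. Localization by Gaussians followed by a deformation of the contour is a standard tool of analytic microlocal analysis \cite{Sj}. Here it is used at all scales. The deformed contours can be cut along suitable level sets of $r_G$, and the cut integrals almost solve the heat equation in the center and the width of the Gaussian. A maximum principle then gives (4).

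Our result is one-sided. We do not prove that every $f$ is sharp, so we obtain neither an exact integral formula for $\alt_f$ in general nor its bi-Lipschitz invariance.

Section~1 collects the facts about the Agmon distance and subanalytic chains that we need. Section~2 contains the proof of Theorem~2. In Section~3 we derive Theorem~1 and the corollaries.

\sect{1. Agmon distance and subanalytic chains}
In this section we record some elementary properties of $\rho_f$, and approximate Agmon neighborhoods by subanalytic sets.
\msn
{\bf 1.1.~The function $\rho_f$.} Fix a ball $B$ around 0, so small that $f=0$ on $\Sigma\cap B$. By \L ojasiewicz's theorem \cite{Lo}, there is a smaller ball $B'$ such that the descending gradient trajectories of $|df|^2$ starting in $B'$ stay in $B$, have bounded length, and converge to points of $\Sigma$. Since $|df|$ decreases along them, we have
$$\rho_f\les C\,|df|\quad\hbox{on}\ B'.\leqno(1.1.1)$$
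A path which starts in $\frac12B'$, leaves $B'$, and has $\int|df||dx|=\ell$ passes, before it leaves $B'$, through a point where $|df|\les C\ell$. By (1.1.1), allowing paths in a domain larger than $B$ therefore changes the germ of $\rho_f$ only by a bounded factor. In particular $\ka_f$ does not depend on $B$.

Clearly $|f|\les\rho_f$. The function $|df|$ is Lipschitz, so it is at least $|df(x)|/2$ on a ball of radius $c\,|df(x)|$ around $x$. This gives
$$\rho_f\ges c\,\bigl(|f|+|df|^2\bigr)\quad\hbox{near}\ 0.\leqno(1.1.2)$$

The number $\ka_f$ is unchanged by holomorphic coordinate changes and by adding variables on which $f$ does not depend. It is also unchanged if $f$ is multiplied by a unit $u$. Indeed, $|f|=o(|df|)$ by the \L ojasiewicz gradient inequality, so $|d(uf)|$ and $|df|$ are comparable. The minimal exponent has the same three properties.
\msn
{\bf 1.2.~Definable families.} The word {\it definable} means globally subanalytic. Let $\{Y_q\}$ be a definable family of compact subsets of $\BB$. We use the following standard facts, see \cite{vdDM,YC}. The constants depend on the family, but not on $q$.
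\ms
(a) The number of connected components of $Y_q$ is bounded. The condition that two points lie in the same component is definable.

(b) If $Y_q$ lies in a ball of radius $r$, then any two points of one component are joined in $Y_q$ by a path of length $\les Cr$.

(c) If $\dim Y_q\les k$, then the $k$-dimensional volume of $Y_q$ is bounded.

(d) On each piece of a finite definable partition of the parameter set, the $Y_q$ are triangulated by a definable family of homeomorphisms from one simplicial complex. This can be done compatibly with finitely many given definable families of subsets.
\ms
A {\it chain} will be a compactly supported subanalytic chain with integer coefficients. Such chains compute the singular homology of compact subanalytic pairs, and Stokes' formula holds for them \cite{Ha}.

Let $A_q\subset Y_q$ be a definable family of compact pairs. Let $Z_q$ be a definable family of relative cycles whose classes in $H_k(Y_q,A_q)$ vanish. Applying (d) and solving the problem simplicially, we get definable families of chains with
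$$Z_q=\Gamma_q+\partial\,\Xi_q,\qquad\Gamma_q\subset A_q,\quad\Xi_q\subset Y_q.\leqno(1.2.1)$$
Only finitely many simplicial problems occur. So by (c), the masses of $\Gamma_q$ and $\Xi_q$ are bounded independently of $q$.
\msn
{\bf 1.3.~Definable Agmon neighborhoods.} From now on $G\in\G$ satisfies $|dG|\les1$ on $\BB$. We call $\int_{\ga}|dG||dz|$ the {\it Agmon length} of $\ga$. The function $d_G$ need not be definable, and the next lemma serves as a substitute. It is in the spirit of the approximation of the inner distance by Kurdyka and Orro \cite{KO}.
\msn
{\bf Lemma.} {\it Fix an integer $L\ges1$ and a definable family of sets $S\subset\BB$. There are a constant $C$ and compact sets $W(S,\sigma)\subset\BB$, depending definably on $S$, $G$, $\La\ges2$ and $\sigma\ges\La^{-L}$, such that}
$$\{z\mid d_G(z,S)<\sigma\}\subset W(S,\sigma)\subset\{z\mid d_G(z,S)\les C\La\sigma\}.\leqno(1.3.1)$$
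\msn
{\it Proof.} Put $\ell_j:=2\La^{-j}$. For $1\les j\les L+1$ and $a\in\BB$, put
$$E_j(a):=\bigl\{z\in\BB\ \big|\ |z-a|\les\ell_{j-1},\ |dG(z)|\les2\sigma/\ell_j\bigr\}.$$
By (1.2)(a), these sets have at most $N$ components for some constant $N$. Call a pair of points a {\it move} if both lie in the same component of some $E_j(a)$. This is a definable relation. By (1.2)(b), the two points of a move satisfy $d_G\les C\La\sigma$.

We claim that there are constants $N_j$ ($0\les j\les L$) with the following property: the endpoints of any path of Agmon length $<\sigma$ and diameter $\les\ell_j$ are connected by at most $N_j$ moves.

For $j=L$ one move suffices. Indeed $2\sigma/\ell_{L+1}\ges1$, so $E_{L+1}(a)$ is the convex set $\BB\cap\{|z-a|\les\ell_L\}$.

Assume the claim for $j$. Take a path starting at $a$, with Agmon length $<\sigma$ and diameter $\les\ell_{j-1}$. Cut it into consecutive arcs of Euclidean length $\ell_j/2$, followed by one shorter arc. Each arc of length $\ell_j/2$ contains a point of $E_j(a)$, and we mark one such point on it. The marked points divide the path into subpaths of length $\les\ell_j$, and the claim applies to each of them. Now travel along the path. On reaching a marked point, jump by one move to the last marked point which lies in the same component of $E_j(a)$. This uses at most $N$ jumps and $N+1$ subpaths. So we may take $N_{j-1}=N+(N+1)N_j$, and the claim follows.

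Every path in $\BB$ has diameter $\les\ell_0$. We can therefore define $W(S,\sigma)$ to be the closure of the set of points connected to $S$ by at most $N_0$ moves. This proves the lemma.

\sect{2. Proof of the estimate for oscillatory integrals}
In this section we prove Theorem~2. The integrals used in the proof are defined in (2.3), compared with each other in (2.4--5), and estimated in (2.6).
\msn
{\bf 2.1.~Notation.} Fix an integer $L\ges\max(4,9/\eta)$, and set
$$\La:=\la^{1/L},\qquad\tau:=\La^7/\la.$$
We may assume that $\La$ is large. All constants are independent of $G$, of $\la$, and of the parameters $p,p',I$ introduced below. A quantity is {\it negligible} if it is $O(e^{-\La})$. By (3) we have
$$r_G\les|dG|,\qquad|r_G(z)-r_G(w)|\les d_G(z,w)\les|z-w|.\leqno(2.1.1)$$

For $z\in\C^m$, write $z^2:=\sum_iz_i^2$ and $\ga_t(z):=(\pi t)^{-m/2}e^{-z^2/t}$. A {\it parameter} is a pair $p=(a,t)$ with $a\in\R^m$, $|a|\les3/4$, and $\la^{-3}\les\de\les\La^{-4}$, where $\de:=\sqrt t$. Set
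$$\aligned\Phi_p(z)&:=i\la G(z)-(z-a)^2/t,\\
B_p(k)&:=\{z\in\C^m\mid|z-a|\les k\La\de\}\subset\BB\qquad(k\les5),\\
D_p&:=B_p(1)\cap\R^m,\\
S_p&:=\{z\in B_p(5)\mid\la\,|dG(z)|\les20\La/\de\}.\endaligned$$
Then $\re\Phi_p\les0$ on $D_p$, and $\re\Phi_p=-\La^2$ on $\partial D_p$. All these objects depend definably on $(G,\La,p)$.
\msn
{\bf 2.2.~Deformation of the contour.} On $B_p(5)$ the gradient of $(z-a)^2/t$ has norm $\les10\La/\de$. Hence
$$|d\Phi_p|\ges\la\,|dG|/2\ges10\La/\de\quad\hbox{on}\ B_p(5)\setminus S_p.\leqno(2.2.1)$$
On this set consider the vector field $-\nabla\re\Phi_p/|d\Phi_p|^2$. Along its trajectories $\re\Phi_p$ decreases at unit speed. By (2.2.1), a trajectory followed for a time $\les2\La^2$ has Euclidean length $\les\La\de/5$ and Agmon length $\les4\La^2/\la$. So the trajectory exists for that long if it starts at a point $z\in B_p(4)$ with $d_G(z,S_p)>4\La^2/\la$.

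Choose a continuous function $T:B_p(4)\to[0,2\La^2]$ which is 0 where $d_G(z,S_p)\les8\La^2/\la$, and is $2\La^2$ where $d_G(z,S_p)\ges12\La^2/\la$. Let $H_s(z)$ be the point reached from $z$ at time $s\,T(z)$, for $s\in[0,1]$. This is a homotopy with $H_0={\rm id}$, and it has the following properties.
\ms
(H1) The function $\re\Phi_p(H_s(z))$ is non-increasing in $s$.

(H2) We have $|H_s(z)-z|\les\La\de$ and $d_G(H_s(z),z)\les4\La^2/\la$.

(H3) Either $\re\Phi_p(H_1(z))=\re\Phi_p(z)-2\La^2$, or $d_G(H_1(z),S_p)<\La^3/\la$.
\ms
This homotopy is used only to show that certain homology classes vanish. The chains over which we integrate come from (1.2.1).

Using the lemma in (1.3), put $W_p:=W(S_p,\La^3/\la)$ and
$$Y_p:=B_p(2)\cap\{\re\Phi_p\les0\},\qquad A_p:=Y_p\cap\bigl(\{\re\Phi_p\les-\La^2\}\cup W_p\bigr).$$
By (H1--3), the class of $D_p$ in $H_m(Y_p,A_p)$ is zero. So there are definable families of chains of bounded mass with
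$$D_p=\Gamma_p+\partial\,\Xi_p,\qquad\Gamma_p\subset A_p,\quad\Xi_p\subset Y_p.\leqno(2.2.2)$$
Note that $d_G(\cdot,S_p)\les C\La^4/\la$ on $W_p$.
\msn
{\bf 2.3.~Cut integrals.} Let $I\subset\R$ be a compact interval of length $\ges\tau$. Let $\vartheta_I$ be the continuous function on $\R$ which is 1 to the left of $I$, is 0 to the right of $I$, and is affine on $I$. Set $\chi_I:=\vartheta_I\circ r_G$. By (2.1.1), its Lipschitz constant is at most $\la$. Define
$$U_p(I):=\int_{\Gamma_p}\chi_I(z)\,e^{i\la G(z)}\,\ga_t(z-a)\,dz,\qquad dz:=dz_1\wedge\cdots\wedge dz_m.$$

We say that $I$ is {\it free at} $p$ if its distance from the set $r_G(S_p)$ is at least $\tau$. In this case, by (2.1.1), $r_G$ takes no value in $I$ on the open set $\{d_G(\cdot,S_p)<\tau\}$. So $\chi_I$ is locally constant on that set, with values 0 and 1.

If moreover $I'\subset I$, then $\chi_{I'}=\chi_I$ on $W_p$. On $\Gamma_p\setminus W_p$ we have $|e^{\Phi_p}|\les e^{-\La^2}$, and $t^{-m/2}$ is bounded by a power of $\La$. Hence
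$$U_p(I)-U_p(I')\ \hbox{is negligible, if $I'\subset I$ and $I$ is free at $p$.}\leqno(2.3.1)$$
\msn
{\bf 2.4.~Change of the contour.} A parameter $p'=(a',t')$ is called a {\it successor} of $p=(a,t)$ if
$$t'=(1-\La^{-3})\,t,\qquad|a'-a|\les\de.$$
Expanding the squares, we then get
$$|\Phi_{p'}-\Phi_p|\les30\La\quad\hbox{on}\ B_p(5).\leqno(2.4.1)$$
\msn
{\bf Lemma.} {\it Let $p'$ be a successor of $p$, and let $I$ be free at both $p$ and $p'$. Put $\omega:=e^{i\la G(z)}\ga_{t'}(z-a')\,dz$. Then $\int_{\Gamma_p}\chi_I\,\omega-U_{p'}(I)$ is negligible.}
\msn
{\it Proof.} The chain $D_p-D_{p'}$ is supported on real points with $|z-a|\ges\frac34\La\de$. There $\re\Phi_p\les-\La^2/2$, so the integral of $\chi_I\omega$ over this chain is negligible by (2.4.1). It is thus enough to prove the same for the cycle
$$Z:=\Gamma_p-\Gamma_{p'}-(D_p-D_{p'})=\partial(\Xi_{p'}-\Xi_p).$$
By (2.2.2) and (2.4.1), we have the inclusions
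$$\aligned\Xi_{p'}-\Xi_p&\subset B_p(3)\cap\{\re\Phi_p\les\La^2\},\\
Z&\subset\{\re\Phi_p\les-\La^2/2\}\cup\{d_G(\cdot,S_p\cup S_{p'})\les C\La^4/\la\}.\endaligned$$
Put $W':=W(S_p\cup S_{p'},\La^5/\la)$ and
$$A':=B_p(4)\cap\bigl(\{\re\Phi_p\les-\La^2/2\}\cup W'\bigr).$$
Apply the homotopy $H$ attached to $p$. By (H1--2), we have $H_s(Z)\subset A'$ for all $s$. By (H2--3), we have $H_1(\Xi_{p'}-\Xi_p)\subset A'$. So $Z$ is homologous to zero in $A'$. By (1.2.1) applied to the pairs $(A',\emptyset)$, we get $Z=\partial\,\Xi'$ for a chain $\Xi'\subset A'$ of bounded mass.

On $W'$ we have $d_G(\cdot,S_p\cup S_{p'})\les C\La^6/\la<\tau$. So $\chi_I$ is locally constant near the compact set $W'$. Let $\chi$ be a mollification of $\chi_I$ at a sufficiently small scale. Then $|d\chi|\les\la$, and $d\chi=0$ near $W'$. The form $\omega$ is holomorphic of top degree, and hence closed. Stokes' formula gives
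$$\Bigl|\int_Z\chi\,\omega\Bigr|=\Bigl|\int_{\Xi'}d\chi\wedge\omega\Bigr|\les C\la\,t^{-m/2}\,e^{-\La^2/2+30\La}.$$
Letting $\chi$ tend uniformly to $\chi_I$, we get the lemma.
\msn
{\bf 2.5.~The mean value inequality.} Let $t'=(1-\La^{-3})t$. Assume that all the pairs $(a',t')$ with $|a'-a|\les\de$ are parameters, and that $I$ is free at each of them and at $p$. We show that
$$|U_p(I)|\les\int_{\R^m}\ga_{t-t'}(a'-a)\,v(a')\,da'+O(e^{-\La})\leqno(2.5.1)$$
for every measurable function $v\ges0$ such that $|U_{(a',t')}(I)|\les v(a')$ whenever $|a'-a|\les\de$.

By analytic continuation, the semigroup identity
$$\ga_t(z-a)=\int_{\R^m}\ga_{t-t'}(a'-a)\,\ga_{t'}(z-a')\,da'$$
holds for complex $z$. We substitute it into the definition of $U_p(I)$. Let $z\in\Gamma_p\subset Y_p$. The inequality $\re\Phi_p(z)\les0$ gives $|e^{i\la G(z)}|\les e^{4\La^2}$. Since $|{\rm Im}\,z|\les2\La\de$, we also have $|\ga_{t'}(z-a')|\les(\pi t')^{-m/2}e^{5\La^2}$ for every real $a'$. On the other hand $t-t'=\La^{-3}\de^2$, so that
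$$\int_{|a'-a|>\de}\ga_{t-t'}(a'-a)\,da'\les Ce^{-\La^3/2}.$$
Hence the region $|a'-a|>\de$ makes a negligible contribution. For $|a'-a|\les\de$ we apply the lemma in (2.4) to the integral over $\Gamma_p$, and (2.5.1) follows.
\msn
{\bf 2.6.~Iteration.} Put $t_0:=\La^{-8}$, and call $(a,t_0)$ an {\it initial parameter} if $|a|\les1/2$. Let $k_0$ be the least integer with $(1-\La^{-3})^{k_0/2}\les\La^{-1}$. Then $k_0\les\La^4$. A {\it stage} consists of $k_0$ consecutive passages to a successor. It divides $\de$ by a factor between $\La$ and $2\La$.

We perform $L$ stages, starting from an initial parameter. Let $t_*$ be the final value of $t$. Then $\la^{-3}\les\sqrt{t_*}\les\la^{-1}$. Since $\sum_{k\ges0}(1-\La^{-3})^{k/2}\les2\La^3$, the centers of all iterated successors of $p=(a,t)$ are within $2\La^3\de$ of $a$. In particular, all the pairs which occur are parameters in the sense of (2.1).

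For a parameter $p$ at the beginning of a stage, put
$$T_p:=\{z\in\BB\mid|z-a|\les3\La^3\de,\ \la\,|dG(z)|\les\La^3/\de\}.$$
This set contains $S_q$ for every $q$ obtained from $p$ in at most $k_0$ steps. By (1.2)(a), it has at most $N$ components for some constant $N$. By (1.2)(b), two points of one component satisfy $d_G\les C\La^6/\la\les\tau$. So the points within $\tau$ of $r_G(T_p)$ are covered by $N$ intervals of length $3\tau$. This gives the following.
\msn
(2.6.1)\quad Every compact interval of length $\ell\ges6N\tau$ contains a compact interval of length $\ges\ell/(2N+2)$ which is free at every $q$ obtained from $p$ in at most $k_0$ steps.
\ms
Set
$$I_0:=[\La^8/\la,\,2\La^8/\la],\qquad\Omega:=\{x\in\BB\cap\R^m\mid r_G(x)\les2\La^8/\la\}.$$
Let $V(a,t):=(\ga_{t-t_*}*1_{\Omega})(a)$ for $t>t_*$, and $V(a,t_*):=1_{\Omega}(a)$.
\msn
{\bf Proposition.} {\it Let $p$ be obtained from an initial parameter in $j$ stages, where $0\les j\les L$. Let $I\subset I_0$ be free at $p$ and have length $\ges(2N+2)^{-j}\La^8/\la$. Then}
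$$|U_p(I)|\les V(p)+C\,(L-j)(k_0+1)\,e^{-\La}.\leqno(2.6.2)$$
\msn
{\it Proof.} Since $\La$ is large, all the lengths in question are at least $6N\tau$. We argue by descending induction on $j$.

Let $j=L$. Then $\de\les\la^{-1}$, and $|dG|\les1$ implies that $S_p$ is the whole ball $B_p(5)$. As $I$ is free, $\chi_I$ is constant on this ball. Its value is 0 or 1, and it can be 1 only if $a\in\Omega$. By (2.2.2) and Stokes' formula we may replace $\Gamma_p$ by $D_p$, on which $|e^{i\la G}|=1$. Hence $|U_p(I)|\les1_{\Omega}(a)$.

Let $j<L$. Choose $I'\subset I$ by (2.6.1). The inductive hypothesis applies to $I'$ at every parameter obtained from $p$ in $k_0$ steps. Now apply (2.5.1) $k_0$ times, going backwards through the stage and using
$$\ga_{t-t'}*V(\cdot,t')=V(\cdot,t).$$
Finally replace $I'$ by $I$, using (2.3.1). Each of these $k_0+1$ operations adds a negligible error. This proves the proposition.
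\msn
{\bf 2.7.~End of the proof of Theorem~2.} Let $p=(a,t_0)$ be an initial parameter. On $S_p$ we have $r_G\les|dG|\les20\La^5/\la$. So $I_0$ is free at $p$, and $\chi_{I_0}=1$ on $W_p$. Therefore $U_p(I_0)$ differs negligibly from
$$u(a):=\int_{\Gamma_p}e^{i\la G(z)}\ga_{t_0}(z-a)\,dz=\int_{D_p}e^{i\la G(x)}\ga_{t_0}(x-a)\,dx.$$
By (2.6.2) with $j=0$, we get
$$\int_{|a|\les1/2}|u(a)|\,da\les\vol\,\Omega+O(\La^4e^{-\La}).\leqno(2.7.1)$$

Take an integer $M$ with $8M\ges LK$, and set
$$\psi:=\sum_{k<M}\frac{(-t_0\Delta/4)^k\phi}{k!},$$
where $\Delta$ is the Laplacian. This function is supported in $\{|a|\les1/2\}$ and is bounded independently of $\la$. Convolution with $\ga_{t_0}$ is the operator $e^{t_0\Delta/4}$, and $|1-e^{-s}\sum_{k<M}s^k/k!|\les s^M$ for $s\ges0$. So Fourier inversion gives
$$\sup|\phi-\ga_{t_0}*\psi|\les Ct_0^M\les C\la^{-K}.$$
The mass of $\ga_{t_0}(x-a)$ outside $D_p$ is negligible. We conclude that
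$$\int_{\R^m}e^{i\la G}\phi\,dx=\int_{|a|\les1/2}\psi(a)\,u(a)\,da+O(\la^{-K}).$$
Since $2\La^8\les\La^9\les\la^{\eta}$, the estimate (4) follows from (2.7.1). Theorem~2 is proved.

\sect{3. Proofs of the main theorem and its corollaries}
In this section we apply Theorem~2 to the real part of $f$, and then deduce Corollaries~2--4.
\msn
{\bf 3.1.~Proof of Theorem~1.} For a test function $\phi$ on $X$ and $\zeta\in\C$, set
$$Z_{\phi}(s):=\int_X|f|^{2s}\phi,\qquad E_{\phi}(\zeta):=\int_Xe^{i\,\re(\zeta f)}\phi,$$
where the integrals are taken for the Lebesgue measure. The function $Z_{\phi}$ extends meromorphically to $\C$. We use the theorem of Davis, L\H orincz and Yang \cite{DLY} that the largest non-trivial pole of this zeta function is the negative of the minimal exponent, the trivial poles being the simple poles at negative integers. We need it in the following form.
\msn
(3.1.1)\quad If $Z_{\phi}(s)/\Gamma(s+1)$ is holomorphic for $\re s>-c$, for all $\phi$ supported in some neighborhood of 0, then $\alt_f\ges c$.
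\ms
After rescaling the coordinates and $f$, we may assume that the ball $B'$ of (1.1) contains $\{|x|\les2\}$, and that $|df|\les1$ there. Fix $c$ with $0<c<\ka_f$. Rescaling further, we may also assume that $\rho_f^{-2c}$ is integrable on $\{|x|\les2\}$.

Identify $X$ with $\R^{2n}$ by $x=u+iv$, and let $m=2n$. For complex $(u,v)\in\BB$ and $\theta\in\R$, put
$$G_{\theta}(u,v):=\tfrac12\Bigl(e^{i\theta}f(x)+\overline{e^{i\theta}f(y)}\Bigr),\qquad x:=u+iv,\quad y:=\bar u+i\bar v.$$
These functions are holomorphic, and they span a real vector space of dimension $\les2$. At real points $G_{\theta}=\re(e^{i\theta}f)$. Moreover
$$|dG_{\theta}|^2=\tfrac12\bigl(|df(x)|^2+|df(y)|^2\bigr).$$
Hence $|df||dx|\les2\,|dG_{\theta}||dz|$ along any path in $\BB$. Projecting paths by $(u,v)\mapsto x$, and using (1.1.1) at their endpoints, we get $\rho_f\les C\,r_{G_{\theta}}$ on $\BB\cap\R^{2n}$.

By Chebyshev's inequality, the set $\{|x|\les1,\ \rho_f\les\varepsilon\}$ has volume $\les C\varepsilon^{2c}$. So Theorem~2 with $\zeta=\la e^{i\theta}$ gives
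$$|E_{\phi}(\zeta)|\les C\,(1+|\zeta|)^{-2c'}\qquad(0<c'<c)\leqno(3.1.2)$$
for every $\phi$ supported in $\{|x|\les1/2\}$.

For $w\in\C\setminus\{0\}$ and $\re s<0$, we have
$$|w|^{2s}=\frac1{\Gamma(-s)}\int_0^{\infty}b^{-s-1}e^{-b|w|^2}db,\qquad e^{-b|w|^2}=\frac1{4\pi b}\int_{\C}e^{-|\zeta|^2/4b}\,e^{i\,\re(\zeta w)}\,d^2\zeta.$$
Put $w=f(x)$ and integrate against $\phi$. If $\re s$ is negative and close to 0, then (3.1.2) and Fubini's theorem give
$$\frac{Z_{\phi}(s)}{\Gamma(s+1)}=\frac{4^s}{\pi\,\Gamma(-s)}\int_{\C}E_{\phi}(\zeta)\,|\zeta|^{-2s-2}\,d^2\zeta.$$
By (3.1.2), the right-hand side is holomorphic for $-c<\re s<0$. The left-hand side is holomorphic on a neighborhood of $\{\re s\ges0\}$. So $\alt_f\ges c$ by (3.1.1). Letting $c$ tend to $\ka_f$, we get Theorem~1.
\msn
{\bf 3.2.~Proof of Corollary~2.} By Theorem~1, it is enough to show that $\ka\ges\alt$ in each case. If $\alt_f\les1$, then $\alt_f=\lct(f)\les\ka_f$, because $|f|\les\rho_f$.

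Let $F(x,y):=f(x)+g(y)$. A path to the critical locus of $F$ projects to paths to the critical loci of $f$ and $g$. So $\rho_F(x,y)\ges\max(\rho_f(x),\rho_g(y))$, and
$$\rho_F^{-2(c+c')}\les\rho_f^{-2c}\,\rho_g^{-2c'}.$$
Hence $\ka_F\ges\ka_f+\ka_g$. On the other hand $\alt_F=\alt_f+\alt_g$ by the Thom-Sebastiani theorem \cite{MSS}. This proves (ii).

If $n\les2$, then $\alt_f\les n/2\les1$. If $n=3$ and $\alt_f>1$, then $D$ has a rational singularity \cite{Sa1}, which is a Du Val point. Up to a unit and a change of coordinates, we then have $f=x_3^2+g(x_1,x_2)$, and (ii) applies. This completes the proof of (i).

Let $f$ be homogeneous of degree $d$. By (1.1), we may define $\rho_f$ using paths in all of $\C^n$. Then $\rho_f(tx)=t^d\rho_f(x)$ for $t>0$. Take $c<\alt_f$. By \cite[Theorem E]{MP1}, we have $c<n/d$. Also $c$ is less than the minimal exponent of $f$ at every other singular point, by semicontinuity and homogeneity. Near such a point, $f$ is a unit times a local equation of the projective hypersurface. So $\rho_f^{-2c}$ is integrable there, by the hypothesis and (1.1). It is therefore integrable on $\{\frac12\les|x|\les1\}$. Its integral over the unit ball equals its integral over this shell multiplied by $\sum_{k\ges0}2^{-2k(n-cd)}<\infty$. This proves (iii).

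At a nonzero singular point, a generic determinant or Pfaffian is a unit times a smaller one in suitable coordinates. So these polynomials are sharp by induction.
\msn
{\bf 3.3.~Proof of Corollary~3.} We have
$$|df(x)|=\limsup_{y\to x}\frac{|f(y)-f(x)|}{|y-x|},$$
and similarly for $g$. So $|dg|$ and $|df|\circ h$ are comparable, and $h$ maps one critical locus onto the other. Moreover $h$ and $h^{-1}$ change arc length and Lebesgue measure by bounded factors. By (1.1), the functions $\rho_g$ and $\rho_f\circ h$ are then comparable near 0. Thus $\ka_g=\ka_f$, and the assertion follows from Theorem~1.
\msn
{\bf 3.4.~Proof of Corollary~4.} If $\theta_k>\theta_{k+1}$, we can replace $(Z_k,\theta_k)$ by $(Z_{k+1},\theta_{k+1})$, which increases the right-hand side of (2). So we may assume $\theta_1\les\cdots\les\theta_s$.

The hypothesis implies $\Sigma\subset Z_k$. Hence a path from $x$ to $\Sigma$ has an initial arc of length $\frac12\dist(x,Z_k)$. On this arc the distance to $Z_k$ is at least $\frac12\dist(x,Z_k)$. This gives $\rho_f(x)\ges c\,\dist(x,Z_k)^{1+\theta_k}$.

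Put $R_k:=\varepsilon^{1/(1+\theta_k)}$ for $k\les s$, and $R_{s+1}:=1$. Near 0, the set $\{\rho_f\les\varepsilon\}$ lies within distance $CR_k$ of $Z_k$ for every $k$. The part of this neighborhood of $Z_k$ which lies in a given ball of radius $R_{k+1}$ is covered by $C(R_{k+1}/R_k)^{2(n-k)}$ balls of radius $R_k$, see \cite{YC}. Applying this for $k=s,\dots,1$, we get
$$\vol\{\rho_f\les\varepsilon\}\les C\,R_1^{2n}\prod_{k=1}^s(R_{k+1}/R_k)^{2(n-k)}=C\prod_{k=1}^sR_k^2.$$
Hence $\ka_f\ges\sum_k1/(1+\theta_k)$, and (2) follows from Theorem~1.

\end{document}
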